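\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Aut}{\operatorname{Aut}}

\journal{}

\begin{document}

\begin{frontmatter}

\title{On Polish groups inducing complete orbit equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orbit equivalence relation is complete if every orbit equivalence relation of a Polish group is Borel reducible to it.
We prove that a Polish group induces a complete orbit equivalence relation if and only if one of its closed subgroups is surjectively universal.
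This is the converse of the Mackey--Hjorth theorem for groups of maximal classification strength.

Such a subgroup exists inside the stabilizer of some point of every complete action.
We also show that a Polish group which classifies all Borel orbit equivalence relations classifies all orbit equivalence relations.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Let $H$ be a Polish group. A {\it Borel $H$-space} is a standard Borel space $Y$ with a Borel action of $H$.
Its orbit equivalence relation is denoted by $E_H^Y$, and the stabilizer of $y\in Y$ by $H_y$.
For equivalence relations $E$ and $F$ on standard Borel spaces, $E\le_BF$ means that some Borel map $f$ satisfies $xEx'\iff f(x)Ff(x')$.
The group $H$ {\it classifies} $E$ if $E\le_BE_H^Y$ for some Borel $H$-space $Y$.
An orbit equivalence relation is {\it complete} if all orbit equivalence relations of all Polish groups are Borel reducible to it.
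This is the complexity of isomorphism of separable C$^*$-algebras \cite{sabok} and of homeomorphism of compact metric spaces \cite{zielinski}.

There is a parallel way of comparing the groups themselves. We say that $H$ {\it involves} $G$ if some closed subgroup of $H$ has a continuous
homomorphism onto $G$. By a theorem of Mackey and Hjorth, $H$ then classifies every orbit equivalence relation of $G$.
Uspenski\u{\i} \cite{uspenskii} found a {\it universal} Polish group, one containing a closed copy of each Polish group.
Answering a question of Kechris, Ding \cite{ding} found a {\it surjectively universal} Polish group, one having each Polish group as a quotient
(see also \cite{PU}). Groups of either kind induce complete orbit equivalence relations. We ask whether completeness can arise in any other way.

\begin{question}\label{main}
Suppose that a Polish group induces a complete orbit equivalence relation. Must it involve every Polish group?
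\end{question}

Sabok asked in \cite{problems} whether such a group can fail to be universal. Ding, Li and Peng \cite{DLP} showed that it can, by proving that one of the
surjectively universal groups of \cite{ding} is not universal. Hevessy and Vejnar \cite{HV} gave another example, the group of bi-absolutely continuous
homeomorphisms of the Hilbert cube. Question~\ref{main} is what remains of Sabok's question after these examples.

In general, Borel reducibility retains little information about the acting group. The trivial group classifies all orbit equivalence relations of compact
groups, and $\Z$ classifies all those of countable abelian groups \cite{GJ}. The closest positive results concern $S_\infty$.
It follows from Hjorth's work \cite{hjorth} that a Polish group classifies isomorphism of countable graphs if and only if it involves $S_\infty$.
Laskowski and Ulrich \cite{LU} proved that a sentence of $L_{\omega_1\omega}$ has a Borel complete expansion exactly when the automorphism group of one of
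its countable models involves $S_\infty$. Allison \cite{allison} proved that a non-Archimedean Polish group involves $S_\infty$ as soon as it classifies
equality of countable sets of reals. Since $S_\infty$ involves only non-Archimedean groups, these results do not show that a group as in
Question~\ref{main} involves even the circle.

In this article we answer Question~\ref{main} affirmatively: {\it a Polish group induces a complete orbit equivalence relation if and only if it has a
surjectively universal closed subgroup} (Theorem~\ref{char}). The proof gives more in two respects. The subgroup lies in the stabilizer of a point of the
given action (Theorem~\ref{stab}). Also, completeness is used only for a family of Borel equivalence relations, so a group which classifies all Borel orbit
equivalence relations classifies the non-Borel ones too.

The proof has three parts. In Section 3 we recover an arbitrary Polish group from a group $\Lambda$ acting on a weighted Hamming cube.
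In Section 4 we turn Borel reductions into large structures which record approximately how $H$ carries one point to another.
In Section 5 we use indiscernibles to make $\Lambda$ act on such a structure, and then lift the elements of $\Lambda$ to $H$.

Several ideas are borrowed. The use of indiscernibles to produce involvement comes from \cite{hjorth}.
Section 3 is a metric version of the generic coloring argument of Baldwin, Friedman, Koerwien and Laskowski \cite{BFKL}.
Our test relations combine the Friedman--Stanley hierarchy \cite{FS} with a summable ideal.
The category arguments are modelled on Hjorth's orbit continuity lemma \cite{hjorthbook} and on gliding hump arguments such as those in \cite{DH}.
Lemma~\ref{local} uses the permutation argument of Cohen's first symmetric model; see \cite{shani} for symmetric models in Borel reducibility.
The main difficulty is to preserve the Hamming metric when passing to indiscernibles, and it is handled by conditions (A5) and (A6) below.

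\section{Review of Polish group actions and indiscernibles}

Our references for descriptive set theory are \cite{kechris} and \cite{gaobook}. We write $\forall^*$ for ``for comeager many''.
A {\it Polish $H$-space} is a Polish space with a continuous action of $H$. The following four results will be quoted.

\begin{theorem}[Ding, \cite{ding}]\label{ding}
Some Polish group has a continuous homomorphism onto every Polish group.
\end{theorem}

\begin{theorem}[Becker--Kechris, \cite{BK}, Theorems 5.2.1 and 2.6.1]\label{bk}
Let $H$ be a Polish group.
\begin{enumerate}
\item[(i)] Every Borel $H$-space has a topology, with the same Borel sets, which makes it a Polish $H$-space.
\item[(ii)] There is a Borel $H$-space $Y$ such that $E_H^X\le_BE_H^Y$ for all Borel $H$-spaces $X$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Mackey--Hjorth, see \cite{gaobook}, Theorem 3.5.2]\label{mh}
Let $H_0$ be a closed subgroup of a Polish group $H$. Every Polish $H_0$-space $X$ is a closed $H_0$-invariant subspace of a Polish $H$-space $Y$
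in which each $H$-orbit meets $X$ in exactly one $H_0$-orbit.
\end{theorem}

\begin{theorem}[Morley, \cite{morley}; see also \cite{keisler}]\label{morley}
Consider a countable first-order theory with built-in Skolem functions, and a countable family of partial types.
Suppose that for each $\beta<\omega_1$ the theory has a model of size at least $\beth_\beta$ omitting these types.
Then for every infinite linear order $\Delta$ it has a model which omits these types and is the Skolem hull of a sequence of distinct order indiscernibles
indexed by $\Delta$.
\end{theorem}

For a relation $S$ and a set $V$, put $S[V]=\{g:\exists h\in V\ (h,g)\in S\}$. Involvement will be obtained from the following standard completion argument
(compare \cite{PU}).

\begin{lemma}\label{criterion}
Let $H,G$ be Polish groups, $\Gamma$ a dense subgroup of $G$, and $S$ a subgroup of $H\times\Gamma$. Suppose that
\begin{enumerate}
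\item[(a)] every neighborhood of $1_G$ contains $S[V]$ for some neighborhood $V$ of $1_H$; and
\item[(b)] $S[H]=\Gamma$, and $S[V]$ is a neighborhood of $1_G$ in $\Gamma$ for every neighborhood $V$ of $1_H$.
\end{enumerate}
Then $H$ involves $G$.
\end{lemma}

{\bf Proof.} By (a), $S$ is the graph of a continuous homomorphism on a subgroup of $H$. Let $H_0$ be the closure of this subgroup.
Since $G$ is complete in its two-sided uniformity, the homomorphism extends to a continuous homomorphism $\Phi:H_0\to G$.
By (b), the image of each nonempty open subset of $H_0$ is somewhere dense. So preimages of meager sets are meager, and $\Phi(H_0)$ is not meager.
It is an analytic subgroup, hence clopen by Pettis' theorem. It is also dense, so it equals $G$.
\hfill$\Box$

\medskip
We now introduce the equivalence relations on which a group will be tested. For a set $I$ and $s\subseteq\N\times I$, let
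$$\|s\|=\sum_{(n,i)\in s}2^{-n}.$$
We write $+$ for symmetric difference, $\supp s$ for the projection of $s$ to $I$, and $s|J$ for $s\cap(\N\times J)$.
An injection $\sigma$ defined on $I$ acts on such sets by $\sigma s=\{(n,\sigma i):(n,i)\in s\}$.
Put ${\cal S}(I)=\{s:\|s\|<\infty\}$. For countable $I$, this is a Polish group with the metric $\|s+t\|$, and the finite sets are dense in it.

\begin{definition}{\rm
For $\omega\le\alpha<\omega_1$, let $X_\alpha$ be the set of pairs $(R,z)$, where $z\subseteq\N\times\N$ and $R$ is a well-founded extensional relation
on $\N$ in which every element has rank at most $\alpha$. Define
$$(R,z)E_\alpha(R',z')\iff\|\sigma z+z'\|<\infty\mbox{ for an isomorphism }\sigma:(\N,R)\to(\N,R').$$}
\end{definition}

The set $X_\alpha$ is Borel in the product topology, and $E_\alpha$ is induced by a Borel action of the Polish group ${\cal S}(\N)\rtimes S_\infty$.
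Well-founded extensional relations are rigid, so the action is free. By the Lusin--Souslin theorem, $E_\alpha$ is a Borel equivalence relation.

\section{Lipschitz maps on a weighted cube}

Fix a countable dense linear order $L$ without endpoints, and a function $\ell:L\to\N$ such that $\ell^{-1}(n)$ is dense for every $n$.
An {\it embedding} of a set $J\subseteq L$ is a strictly increasing map $J\to L$ preserving $\ell$. Let $\Aut(L)$ be the group of embeddings of $L$ onto itself.

Let $Q$ be the set of finite subsets of $L$, and put $Q_J=\{q\in Q:q\subseteq J\}$.
We give $Q$ the metric $\|q+q'\|$, where $\|q\|=\sum_{i\in q}2^{-\ell(i)}$.

Let $\Lambda=\Z^{(L)}\rtimes\Aut(L)$. Its elements are the pairs $w=(\lambda,\pi)$, where $\lambda:L\to\Z$ is finitely supported and $\pi\in\Aut(L)$.
The group $\Lambda$ acts isometrically on $Q$ by
$$wq=\{i:\lambda(i)\mbox{ is odd}\}+\pi q.$$
We use $\Z$ rather than $\Z/2$ because $\Lambda$ will later have to act on a linear order. For finite $J\subseteq L$ and $\epsilon>0$, put
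$$|w|=\sum_{\lambda(i)\ne0}2^{-\ell(i)},\qquad\Lambda(J,\epsilon)=\{w=(\lambda,\pi):|w|<\epsilon,\ \pi\upharpoonright J={\rm id}\}.$$

\begin{proposition}\label{cube}
Let $\Gamma$ be a countable dense subgroup of a Polish group $G$. There is a subgroup $T$ of $\Lambda\times\Gamma$ such that
\begin{enumerate}
\item[(T1)] $T[\Lambda]=\Gamma$, and each $T[\Lambda(J,\epsilon)]$ is a neighborhood of $1_G$ in $\Gamma$; and
\item[(T2)] for every neighborhood $N$ of $1_G$ there is a $v\in\Lambda$ such that $g\in N$ whenever $(w,g)\in T$ and $|v^{-1}wv|\le1$.
\end{enumerate}
\end{proposition}

{\bf Proof.} Let $d\le1$ be a compatible left-invariant metric on $G$. Let $M$ be the countable set of all functions on $G$ of the form
$$x\mapsto\min_{j\le k}\,(n_jd(x,\gamma_j)+r_j)\qquad(k,n_j\in\N,\ \gamma_j\in\Gamma,\ r_j\in\mathbb Q),$$
with the supremum metric. The group $\Gamma$ acts isometrically on $M$ by $(gm)(x)=m(g^{-1}x)$, and $g\mapsto gm$ is continuous for each $m$.
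Any 1-Lipschitz map $\psi$ from a nonempty finite set $F\subseteq Q$ into $M$ extends to a 1-Lipschitz map $Q\to M$, by McShane's formula
$$q\mapsto\min_{q'\in F}\,(\psi(q')+\|q+q'\|).\eqno(1)$$

Firstly, we construct a 1-Lipschitz map $\varphi:Q\to M$ with the following extension property.
\begin{enumerate}
\item[(E)] Let $J\subseteq J'\subseteq L$ be finite, $\psi:Q_{J'}\to M$ be 1-Lipschitz, $c\in Q$, and $\sigma$ be an embedding of $J$.
If $\varphi(c+\sigma q)=\psi(q)$ for all $q\in Q_J$, then $\sigma$ extends to an embedding $\sigma'$ of $J'$ such that $\varphi(c+\sigma'q)=\psi(q)$
for all $q\in Q_{J'}$.
\end{enumerate}
At each stage $\varphi$ is defined and 1-Lipschitz on $Q_K$ for a finite set $K$. We start with $K=\emptyset$ and any value of $\varphi(\emptyset)$.
By (1) we may enlarge $K$ at will, so we can arrange that these sets exhaust $L$.
There are countably many tuples $(J,J',\psi,c,\sigma)$, and we treat one at each stage.

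Enlarge $K$ to contain $c\cup\sigma J$. If the hypothesis of (E) fails, there is nothing to do. Otherwise, extend $\sigma$ to an embedding $\sigma'$ of $J'$
with $\sigma'(J'\setminus J)\cap K=\emptyset$. For $q\in Q_{J'}$ and $q'\in Q_K$ we have
$$\begin{array}{ll}\|c+\sigma'q+q'\|&=\|q\setminus J\|+\|c+\sigma(q\cap J)+q'\|\\
&\ge\|\psi(q)-\psi(q\cap J)\|_\infty+\|\psi(q\cap J)-\varphi(q')\|_\infty\\
&\ge\|\psi(q)-\varphi(q')\|_\infty.\end{array}$$
So setting $\varphi(c+\sigma'q)=\psi(q)$ gives a well-defined 1-Lipschitz extension of $\varphi$. Extend it to $Q_{K\cup\sigma'J'}$ by (1).
This completes the construction.

The map $\varphi$ is onto. Indeed, given $m\in M$, take a nonempty finite $J'$ with $\|J'\|\ge\|m-\varphi(\emptyset)\|_\infty$.
By (1) there is a 1-Lipschitz $\psi:Q_{J'}\to M$ with $\psi(\emptyset)=\varphi(\emptyset)$ and $\psi(J')=m$. Now apply (E) with $J=c=\emptyset$.

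Secondly, define the subgroup
$$T=\{(w,g)\in\Lambda\times\Gamma:\varphi(wq)=g\varphi(q)\mbox{ for all }q\in Q\}.$$
Let $g\in\Gamma$ and $c\in Q$, and let $\sigma$ be an embedding of a finite set $J$ such that
$$\varphi(c+\sigma q)=g\varphi(q)\quad\mbox{for all }q\in Q_J.\eqno(2)$$
We claim that $\sigma$ extends to some $\pi\in\Aut(L)$ with $((\chi_c,\pi),g)\in T$, where $\chi_c$ is the characteristic function of $c$.
We go back and forth, preserving (2). To enlarge the domain of $\sigma$, apply (E) to $c$, $\sigma$ and $\psi(q)=g\varphi(q)$.
To enlarge its range, apply (E) to $\emptyset$, $\sigma^{-1}$ and $\psi(q)=g^{-1}\varphi(c+q)$, and invert the resulting embedding. The claim follows.

We check (T1). For any $g\in\Gamma$ there is a $c$ with $\varphi(c)=g\varphi(\emptyset)$, so the claim with $J=\emptyset$ gives $g\in T[\Lambda]$.
Given $J$ and $\epsilon$, choose $i\notin J$ with $2^{-\ell(i)}<\epsilon$. All $g\in\Gamma$ close enough to $1_G$ satisfy
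$\|g\varphi(q)-\varphi(q)\|_\infty\le2^{-\ell(i)}$ for every $q\in Q_J$. For such $g$, the equations
$$\psi(q)=\varphi(q),\qquad\psi(q\cup\{i\})=g\varphi(q)\qquad(q\in Q_J)$$
define a 1-Lipschitz map on $Q_{J\cup\{i\}}$. By (E), there is an $i'$ with $\ell(i')=\ell(i)$ such that (2) holds for $c=\{i'\}$ and $\sigma={\rm id}_J$.
The claim gives $g\in T[\Lambda(J,\epsilon)]$.

For (T2), choose $n\ge1$ such that $N$ contains the closed ball of radius $1/n$ about $1_G$.
Choose $c$ with $\varphi(c)=nd(\cdot,1_G)$, and put $v=(\chi_c,{\rm id})$. If $(w,g)\in T$, then
$$nd(g,1_G)=\|g\varphi(c)-\varphi(c)\|_\infty\le\|wc+c\|=\|(v^{-1}wv)\emptyset\|\le|v^{-1}wv|.$$
This proves (T2).
\hfill$\Box$

\section{Borel reductions and transport systems}

Fix a Polish group $H$ and a Polish $H$-space $Y$, with complete compatible metrics on both.
Let $\cal B$ and $\cal O$ be countable bases of nonempty open sets for $H$ and $Y$, respectively.
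We assume that $H\in\cal B$ and that $\cal B$ is closed under products and inverses.

A {\it cell} over a set $I$ is a triple $U=(p,b,r)$, where $p$ is a finite injective sequence from $I$, $b$ is a finite subset of $\N\times I$,
and $r$ is a positive rational. Put $\supp U=\ran p\cup\supp b$. For finite $s\subseteq\N\times I$, put $U+s=(p,b+s,r)$. Cells are partially ordered by
$$(p',b',r')\le(p,b,r)\iff p'\supseteq p\ \mbox{ and }\ \|b+b'\|+r'\le r,$$
and $U\mapsto U+s$ preserves this order.

When $I$ is countably infinite, let $Z(I)$ be the Polish space of pairs $(e,z)$, where $e:\N\to I$ is a bijection and $z\in{\cal S}(I)$.
A cell $U=(p,b,r)$ then determines the nonempty open set
$$[U]=\{(e,z)\in Z(I):p\subseteq e,\ \|z+b\|<r\},$$
and $U'\le U$ implies $[U']\subseteq[U]$. If $u\in[U_1]\cap\cdots\cap[U_n]$, then there are cells $U\le U_1,\cdots,U_n$ for which $[U]$ is an arbitrarily
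small neighborhood of $u$. We use this fact without further mention.

In the next definition, one should think of a map from $Z(I)$ into one orbit of $Y$. Then $\Omega_O(U)$ says that the generic point of $[U]$ is mapped into $O$,
and $\Theta_B(U,U')$ says that generic points of $[U]$ and $[U']$ have images related by an element of $B$.

\begin{definition}{\rm
A {\it transport system} on a set $I$ consists of binary relations $\Theta_B$ $(B\in\cal B)$ and unary relations $\Omega_O$ $(O\in\cal O)$ on the cells
over $I$, a set $P\subseteq I$, a cell $U_0$, and a set $V_0\in\cal B$ containing $1_H$, subject to the following conditions.
\begin{enumerate}
\item[(A1)] $\Theta_H(U,U')$ always holds. The statements $\Theta_B(U,U')$ and $\Omega_O(U)$ remain true when $B,O$ are enlarged, and when $U,U'$ are replaced
by smaller cells.
\item[(A2)] $\Theta_B(U,U')$ implies $\Theta_{B^{-1}}(U',U)$. If $\Theta_B(U,U')$ and $\Theta_{B'}(U',U'')$, then $\Theta_{B'B}(U,U'')$.
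\item[(A3)] Let $\epsilon>0$. If $\Theta_B(U,U')$, then $\Theta_{B_1}(U_1,U_1')$ for some $U_1\le U$, $U_1'\le U'$ and $B_1$ with $\overline{B_1}\subseteq B$ and
$\diam B_1<\epsilon$. For every $U$ there are $U_1\le U$ and $O$ with $\diam O<\epsilon$ and $\Omega_O(U_1)$.
\item[(A4)] If $\Omega_O(U)$ and $\Omega_{O'}(U)$, then $O\cap O'\ne\emptyset$. If $\Omega_O(U)$, $\Omega_{O'}(U')$ and $\Theta_B(U,U')$,
then $BO\cap O'\ne\emptyset$.
\item[(A5)] Let $s\subseteq\N\times P$ be finite, with $\supp s$ disjoint from $\supp U\cup\supp U'$. Then
$$\Theta_B(U,U')\iff\Theta_B(U+s,U'+s),\qquad\Omega_O(U)\iff\Omega_O(U+s).$$
\item[(A6)] Let $s,t\subseteq\N\times P$ be finite. If $\Theta_{V_0}(U,U')$ for some $U\le U_0+s$ and $U'\le U_0+t$, then $\|s+t\|\le1$.
\end{enumerate}}
\end{definition}

\begin{proposition}\label{large}
Let $\beta<\omega_1$ and $\alpha=\omega+\beta+1$. If $E_\alpha\le_BE_H^Y$, then there is a transport system with $|I|=|P|=\beth_\beta$.
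\end{proposition}

The rest of this section is the proof. We build a transport system in a forcing extension, and then find a part of it in the ground model $\bf V$.

Let $f:X_\alpha\to Y$ be a Borel reduction. Give $X_\alpha$ a Polish topology $\tau$ which refines the product topology, has the same Borel sets,
and makes $f$ continuous (\cite{kechris}, Section 13). Fix a complete metric for $\tau$, and a countable base $\cal C$ containing $X_\alpha$ and all sets
$f^{-1}(O)$ with $O\in\cal O$. In forcing extensions, these objects and the action of $H$ on $Y$ are interpreted through their codes.
By Shoenfield's theorem they keep the properties just stated. In particular, $f$ remains a reduction.

Put $\mu=\beth_\beta$ and $\kappa=\mu^+$. Let $D$ be the set of all sets of rank less than $\alpha$ in $\bf V$, so that $|D|=2^\mu\ge\kappa$.
Let $I$ be the disjoint union of $D$ and $\kappa$. Fix in $\bf V$ a set $a\subseteq\N\times\kappa$ such that every column $\{n:(n,\xi)\in a\}$ is finite,
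and every finite subset of $\N$ is the column of $\kappa$ many $\xi$.

Let $\mathbb P$ be the forcing whose conditions are the partial functions $\kappa\times D\to2$ of size at most $\mu$.
Decreasing sequences of length at most $\mu$ have lower bounds, so $\mathbb P$ adds no new $\mu$-sequences of elements of $\bf V$.
Let $c:\kappa\times D\to2$ be generic, and put $c_\xi=\{d\in D:c(\xi,d)=1\}$. Since $|D|>\mu$, the sets $c_\xi$ are distinct and are not in $\bf V$.
Identifying $\xi$ with $c_\xi$, we transfer membership on the transitive set $D\cup\{c_\xi:\xi<\kappa\}$ to a relation $R_c$ on $I$.
It is well-founded and extensional, with all ranks at most $\alpha$.

Now make $I$ countable by the collapse with finite conditions, and work in the resulting extension of ${\bf V}[c]$. For $u=(e,z)\in Z(I)$, let
$$x_c(u)=(e^{-1}R_c,\ e^{-1}(a+z))\in X_\alpha,$$
where $e^{-1}R_c$ is the pullback of $R_c$ to $\N$. The map $x_c$ is Borel, and all its values are $E_\alpha$-equivalent.
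For $B\in\cal B$ and $C\in\cal C$, define
$$\begin{array}{rcl}\Theta_B(U,U')&\iff&\forall^*(u,u')\in[U]\times[U']\ \ f(x_c(u'))\in B\cdot f(x_c(u)),\\
\Xi_C(U)&\iff&\forall^*u\in[U]\ \ x_c(u)\in C,\end{array}$$
and put $\Omega_O=\Xi_{f^{-1}(O)}$. The collapse is weakly homogeneous, so these relations depend only on $c$ and belong to ${\bf V}[c]$.

Conditions (A1) and (A4) are immediate, and (A2) follows from the Kuratowski--Ulam theorem. For (A3), write $B$ as a union of basic sets $B_1$ of small
diameter whose closures lie in $B$. For one of them, the analytic set of pairs with $f(x_c(u'))\in B_1\cdot f(x_c(u))$ is nonmeager in $[U]\times[U']$.
It is therefore comeager in a product of smaller cells. The same argument applies to $\Omega$ and to $\Xi$.

\begin{lemma}\label{local}
Let $J=\supp U\cup\supp U'$, and let $s\subseteq\N\times(\kappa\setminus J)$ be finite. Then
$\Theta_B(U,U')\iff\Theta_B(U+s,U'+s)$ and $\Xi_C(U)\iff\Xi_C(U+s)$.
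\end{lemma}

{\bf Proof.} We treat $\Theta_B$; the proof for $\Xi_C$ is the same. If the equivalence fails, some $\rho\in\mathbb P$ decides the two statements in
opposite ways. Let $K\subseteq\kappa$ be the projection of the domain of $\rho$, so $|K|\le\mu$.

Every finite subset of $\N$ occurs $\kappa$ times among the columns of $a$ outside $J$, and the same is true of $a+s$.
Matching equal columns, we find in $\bf V$ a permutation $\sigma$ of $I$ which fixes $D\cup J$ pointwise and satisfies
$$\sigma a=a+s,\qquad\sigma(K\setminus J)\cap K=\emptyset.$$
Define the condition $\sigma\rho$ by $(\sigma\rho)(\sigma\xi,d)=\rho(\xi,d)$. It is compatible with $\rho$, because $K\cap\sigma K\subseteq J$.

Consider a generic $c$ extending $\rho\cup\sigma\rho$, and put $c'(\xi,d)=c(\sigma\xi,d)$.
Then $c'$ is also a generic extending $\rho$, and ${\bf V}[c']={\bf V}[c]$. As $\sigma$ is an isomorphism from $R_{c'}$ to $R_c$, we have
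$$x_{c'}(e,z)=x_c(\sigma e,\ \sigma z+s).$$
The homeomorphism $(e,z)\mapsto(\sigma e,\sigma z+s)$ carries $[U]$ onto $[U+s]$ and $[U']$ onto $[U'+s]$.
Hence $\Theta_B(U,U')$ holds for $c'$ if and only if $\Theta_B(U+s,U'+s)$ holds for $c$. This contradicts the choice of $\rho$.
\hfill$\Box$

\medskip
The next lemma is the only place where we use that $f$ sends inequivalent points to inequivalent points.

\begin{lemma}\label{separate}
There are a cell $U_0$, a finite set $J_0\subseteq I$ and a set $V_0\in\cal B$ containing $1_H$ such that {\rm (A6)} holds with $P=\kappa\setminus J_0$.
\end{lemma}

{\bf Proof.} Suppose not. For $k\ge1$ we construct cells $U_k,U_k'$ with first coordinates $p_k,p_k'$, sets $B_k\in\cal B$ and $C_k,C_k'\in\cal C$,
and finite sets $s_k,t_k\subseteq\N\times\kappa$, such that
\begin{enumerate}
\item[(i)] $\Theta_{B_k}(U_k,U_k')$, $\Xi_{C_k}(U_k)$ and $\Xi_{C_k'}(U_k')$;
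\item[(ii)] the closures of $B_{k+1},C_{k+1},C_{k+1}'$ have diameter less than $2^{-k}$ and lie in $B_k,C_k,C_k'$, respectively;
\item[(iii)] $U_{k+1}\le U_k+s_k$ and $U_{k+1}'\le U_k'+t_k$;
\item[(iv)] $\|s_k+t_k\|>1$, and the sets $F_k=\supp(s_k\cup t_k)$ are pairwise disjoint; and
\item[(v)] both $\ran p_{k+1}$ and $\ran p_{k+1}'$ contain $F_k\cup\ran p_k\cup\ran p_k'$.
\end{enumerate}
Start with $U_1=U_1'=(\emptyset,\emptyset,1)$, $B_1=H$ and $C_1=C_1'=X_\alpha$.

Assume (i) holds for $k$. The set $B_k$ is covered by those $B\in\cal B$ for which $VB\subseteq B_k$ for some $V\in\cal B$ containing $1_H$.
By the Baire property, there are such $B,V$ and cells $W\le U_k$, $W'\le U_k'$ with $\Theta_B(W,W')$. Let
$$J=\supp W\cup\supp W'\cup F_1\cup\cdots\cup F_{k-1}.$$
The conclusion of the lemma fails for $(W',J,V)$. So there are finite $s_k,t_k\subseteq\N\times(\kappa\setminus J)$ with $\|s_k+t_k\|>1$,
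and cells $W_1\le W'+s_k$ and $W_2\le W'+t_k$ with $\Theta_V(W_1,W_2)$. By Lemma~\ref{local} and monotonicity,
$$\Theta_B(W+s_k,W_1),\qquad\Xi_{C_k}(W+s_k),\qquad\Xi_{C_k'}(W_2).$$
By (A2) we get $\Theta_{B_k}(W+s_k,W_2)$. Now shrink $W+s_k$ and $W_2$, as in the proof of (A3), to obtain (ii) and the instance $k+1$ of (i).
Then lengthen their first coordinates to obtain (v). This gives $U_{k+1}$ and $U_{k+1}'$.

Let $h$, $x=(R,z)$ and $x'=(R',z')$ be the unique points of $\bigcap B_k$, $\bigcap C_k$ and $\bigcap C_k'$.
By (i), we can choose $u_k=(e_k,z_k)\in[U_k]$ and $u_k'\in[U_k']$ with
$$x_c(u_k)\in C_k,\qquad x_c(u_k')\in C_k',\qquad f(x_c(u_k'))\in B_k\cdot f(x_c(u_k)).$$
Since $f$ is $\tau$-continuous, $f(x')=h\cdot f(x)$. Thus $xE_\alpha x'$.

On the other hand, by (iv) and (v), $e=\bigcup p_k$ and $e'=\bigcup p_k'$ are bijections from $\N$ onto the same set $I_0$, which contains every $F_k$.
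The sequence $x_c(u_k)$ converges to $x$ in the product topology. Hence $R$ is the pullback of $R_c$ by $e$, and $ez$ is the pointwise limit of $(a+z_k)|I_0$.
By (iii), $\|z_k+s_1+\cdots+s_{k-1}\|<1$. The same holds on the primed side, with $t_k$ in place of $s_k$. Fatou's lemma gives
$$\Big\|ez+a|I_0+\bigcup_ks_k\Big\|\le1,\qquad\Big\|e'z'+a|I_0+\bigcup_kt_k\Big\|\le1.$$
By (iv), it follows that $\|ez+e'z'\|=\infty$. But $(e')^{-1}e$ is the only isomorphism from $R$ to $R'$. So $x$ and $x'$ are not $E_\alpha$-equivalent,
a contradiction.
\hfill$\Box$

\medskip
{\bf Proof of Proposition~\ref{large}.} By the two lemmas we have a transport system on $I$ with $P=\kappa\setminus J_0$.
Conditions (A1)--(A6) refer to $H$ and $Y$ only through absolute relations between basic open sets, so it is a transport system in ${\bf V}[c]$.
In ${\bf V}[c]$, choose $I_1\subseteq I$ of size $\mu$ which contains $\supp U_0$ and $\mu$ elements of $P$, and which contains the supports of witnesses
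to (A3) for all cells over $I_1$ and all rational $\epsilon$. The restriction to $I_1$ is a transport system.
It is coded by a $\mu$-sequence of elements of $\bf V$, and so are enumerations of $I_1$ and $I_1\cap P$. All of these therefore belong to $\bf V$.
\hfill$\Box$

\section{Stabilizers and complete orbit equivalence relations}

We keep $H$, $Y$, $\cal B$ and $\cal O$ from Section 4. Until the end of Proposition~\ref{lift}, assume that $E_\alpha\le_BE_H^Y$ for all
$\omega\le\alpha<\omega_1$.

Let $\Delta=L\times\Z$, ordered lexicographically. The group $\Lambda$ acts on $\Delta$ by the order automorphisms
$$(\lambda,\pi)(i,m)=(\pi i,\ m+\lambda(\pi i)).$$

\begin{lemma}\label{em}
There are a transport system on a countable set $I$ with $\Delta\subseteq P$, an action of $\Lambda$ on $I$ extending its action on $\Delta$,
and sets $I_K\subseteq I$ for finite $K\subseteq\Delta$, such that
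\begin{enumerate}
\item[(i)] $\Lambda$ preserves all $\Theta_B$ and $\Omega_O$, and fixes $\supp U_0$ pointwise;
\item[(ii)] the sets $I_K$ increase with $K$ and cover $I$, and $I_K\cap\Delta=K$;
\item[(iii)] an element of $\Lambda$ fixing $K$ pointwise fixes $I_K$ pointwise; and
\item[(iv)] for cells over $I_K$, the witnesses in {\rm (A3)} can be chosen over $I_K$.
\end{enumerate}
\end{lemma}

{\bf Proof.} A cell is described by a finite tuple from $I$ and one of countably many shapes. So a transport system is a structure on $I$ in a countable language,
with relation symbols for $P$ and for the instances of $\Theta_B$ and $\Omega_O$ at given shapes, and with constants for the elements of $\supp U_0$.

Take the systems given by Proposition~\ref{large}. For uncountably many $\beta$, the set $V_0$ and the shape of $U_0$ are the same, and we keep only these systems.
Expand each of them by a bijection from $I$ onto $P$, by its inverse, and by Skolem functions.
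Each of (A1)--(A6) is a countable conjunction of statements $\forall\bar x\bigvee_n\phi_n(\bar x)$ with $\phi_n$ first-order.
So these conditions say that countably many partial types are omitted.

By Theorem~\ref{morley}, there is a transport system on a set $I$ which is the Skolem hull of indiscernibles indexed by $\Delta$.
Applying the bijection, we may take the indiscernibles in $P$, and we identify them with $\Delta$.
Every order automorphism of $\Delta$ extends uniquely to an automorphism of the structure. This gives the action and (i).

Let $I_K$ be the Skolem hull of $K$. Then (iii) is clear. As $I_K$ is an elementary substructure, it omits the same types, which gives (iv).
Finally, suppose that some $\delta\in\Delta\setminus K$ is the value of a term at $K$. Choose another tuple of the same order type as $K$ for which the
corresponding cut contains two points. By indiscernibility, the term takes both of them as its value, which is absurd. So $I_K\cap\Delta=K$.
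\hfill$\Box$

\medskip
Fix such a system. We next translate it by the infinite set
$$A=\{(\ell(i),(i,0)):i\in L\}\subseteq\N\times\Delta.$$
For $w=(\lambda,\pi)\in\Lambda$ we have $wA=\{(\ell(i),(i,\lambda(i))):i\in L\}$. Thus $\partial w=wA+A$ is finite, and
$$\|\partial w\|=2|w|,\qquad\partial(ww')=w(\partial w')+\partial w.$$
We obtain actions of $\Lambda$ on cells and on $Z=Z(I)$ by
$$w*(p,b,r)=(wp,\ wb+\partial w,\ r),\qquad w*(e,z)=(we,\ wz+\partial w).$$
The second action is by homeomorphisms, and $w*[U]=[w*U]$. Define
$$\Theta_B^*(U,U')\iff\Theta_B(U+A|K,\ U'+A|K),\qquad\Omega_O^*(U)\iff\Omega_O(U+A|K),$$
where $K\subseteq\Delta$ is any finite set containing all points of $\Delta$ in the supports of the cells on the left.
By (A5), the choice of $K$ does not matter.

\begin{lemma}\label{twist}
The relations $\Theta_B^*$ and $\Omega_O^*$ satisfy {\rm (A1)--(A4)} and are invariant under the action $*$.
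If $\Theta_{V_0}^*(U,U')$ for some $U\le w*U_0$ and $U'\le U_0$, then $|w|\le1$.
\end{lemma}

{\bf Proof.} For (A1), (A2) and (A4), use one $K$ for all the cells concerned.

For (A3), suppose $\Theta_B^*(U,U')$ and choose $K$ such that $U,U'$ are cells over $I_K$.
By Lemma~\ref{em}(iv), there are witnesses $U_1,U_1'$ over $I_K$ for the pair $(U+A|K,U'+A|K)$.
Since $I_K\cap\Delta=K$, the same $K$ may be used to compute $\Theta^*$ at $(U_1+A|K,U_1'+A|K)$. These two cells are the required witnesses.
The argument for $\Omega^*$ is the same.

Let $w\in\Lambda$. If $wK$ contains $\supp\partial w$, then $\partial w+A|wK=w(A|K)$, and so
$$(w*U)+A|wK=w(U+A|K).$$
Taking $K$ large, we get invariance from Lemma~\ref{em}(i).

For the last assertion, note that $w*U_0=U_0+\partial w$. Apply (A6) with $s=\partial w+A|K$ and $t=A|K$, for a large $K$. It gives $2|w|=\|\partial w\|\le1$.
\hfill$\Box$

\begin{proposition}\label{lift}
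There are a point $y\in Y$ and a subgroup $S$ of $H_y\times\Lambda$ such that
\begin{enumerate}
\item[(S1)] $S[H]=\Lambda$, and for every neighborhood $V$ of $1_H$ the set $S[V]$ contains some $\Lambda(J,\epsilon)$; and
\item[(S2)] $|w|\le1$ for all $w\in S[V_0]$.
\end{enumerate}
\end{proposition}

{\bf Proof.} For $u,u'\in Z$, write $\Theta_B^*(u,u')$ if $\Theta_B^*(U,U')$ for some cells with $u\in[U]$ and $u'\in[U']$. Define $\Omega_O^*(u)$ in the same way. Put
$$H(u,u')=\{h\in H:\Theta_B^*(u,u')\mbox{ for all }B\in{\cal B}\mbox{ containing }h\}.$$
Lemma~\ref{twist} and continuity of the group operations give
$$\begin{array}{c}H(u',u)=H(u,u')^{-1},\qquad H(u',u'')H(u,u')\subseteq H(u,u''),\\[2pt] H(w*u,w*u')=H(u,u').\end{array}\eqno(3)$$

Call a pair $(u,u')$ {\it good} if $H(u,u')$ meets every $B$ for which $\Theta_B^*(u,u')$ holds.
For a good pair, $H(u,u')$ is nonempty by (A1). We claim that comeager many pairs are good.
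Fix $B$ and a rational $\epsilon>0$. By (A3), the pairs satisfying $\Theta_{B_1}^*$ for some $B_1$ with $\overline{B_1}\subseteq B$ and $\diam B_1<\epsilon$
form a dense open subset of the open set of pairs satisfying $\Theta_B^*$. Discard the nowhere dense difference, for all $B$ and $\epsilon$.
If a remaining pair $(u,u')$ satisfies $\Theta_B^*$, we can choose successively sets $B_n$ with $\Theta_{B_n}^*(u,u')$, whose closures are nested in $B$
and whose diameters tend to $0$. Their common point lies in $H(u,u')\cap B$. This proves the claim.

By the Kuratowski--Ulam theorem, the set
$$Z_0=\{u\in Z:\forall^*u'\ (u,u')\mbox{ is good}\}$$
is comeager. It is also invariant under $*$. Using (A3), fix $u\in Z_0\cap[U_0]$ such that for each $n$ there is an $O_n$ with $\diam O_n<2^{-n}$
and $\Omega_{O_n}^*(u)$. By (A4) any two of the sets $O_n$ meet, so they converge to a point $y\in Y$. Define
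$$S=\{(h,w)\in H\times\Lambda:h\in H(w*u,u)\}.$$

Firstly, we verify (S1). For $w\in\Lambda$, both $(w*u,u')$ and $(u,u')$ are good for comeager many $u'$. For any such $u'$, (3) gives
$$(h_2^{-1}h_1,w)\in S\quad\mbox{for all }h_1\in H(w*u,u'),\ h_2\in H(u,u').\eqno(4)$$
Hence $S[H]=\Lambda$.

Let $V$ be a neighborhood of $1_H$. Take an element of some nonempty $H(u,u')$, and a basic neighborhood $B$ of it with $B^{-1}B\subseteq V$.
There are cells $U,U'$ with $u\in[U]$ and $\Theta_B^*(U,U')$. If $w*u\in[U]$, then in (4) we can choose $u'\in[U']$ and $h_1,h_2\in B$, and so $w\in S[V]$.
It remains to find $J,\epsilon$ with $\Lambda(J,\epsilon)*u\subseteq[U]$.
Write $U=(p,b,r)$ and $u=(e,z)$. Choose finite sets $J\subseteq L$ and $K\subseteq J\times\Z$ with $\supp U\subseteq I_K$.
Choose $\epsilon>0$ such that $2\epsilon<r-\|z+b\|$ and $\epsilon<2^{-\ell(i)}$ for all $i\in J$.
Every $w\in\Lambda(J,\epsilon)$ fixes $K$ pointwise, hence fixes $p$ and $b$. Thus $p\subseteq we$ and
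$$\|wz+\partial w+b\|\le\|z+b\|+2|w|<r.$$
So $w*u\in[U]$, and (S1) holds.

Secondly, $S$ is a subgroup. If $(h,w),(h',w')\in S$, then (3) gives $h'\in H(ww'*u,w*u)$, and therefore $hh'\in H(ww'*u,u)$.
Also $h^{-1}\in H(u,w*u)=H(w^{-1}*u,u)$.

Finally, let $(h,w)\in S$. By invariance, $\Omega_{O_n}^*(w*u)$ holds for all $n$. So (A4) gives $BO_n\cap O_n\ne\emptyset$ for all $n$ and all $B\in\cal B$
containing $h$. By continuity of the action, $h\cdot y=y$. If moreover $h\in V_0$, then $\Theta_{V_0}^*(w*u,u)$.
As $u\in[U_0]$, this is witnessed by cells below $w*U_0$ and $U_0$. Lemma~\ref{twist} gives $|w|\le1$, which is (S2).
\hfill$\Box$

\medskip
We can now prove the main results.

\begin{theorem}\label{stab}
Let $H$ be a Polish group and $Y$ a Borel $H$-space. Suppose that $E_\alpha\le_BE_H^Y$ for all $\omega\le\alpha<\omega_1$, as is the case when $E_H^Y$ is complete.
Then some stabilizer $H_y$ has a surjectively universal closed subgroup.
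\end{theorem}

{\bf Proof.} By Theorem~\ref{bk}(i) we may assume that $Y$ is a Polish $H$-space. Let $y$ and $S$ be given by Proposition~\ref{lift}.
By Theorem~\ref{ding}, let $G$ be a surjectively universal Polish group. Choose a countable dense subgroup $\Gamma$ of $G$, and let $T$ be given by
Proposition~\ref{cube}. Then
$$S'=\{(h,g):\exists w\in\Lambda\ ((h,w)\in S\mbox{ and }(w,g)\in T)\}$$
is a subgroup of $H_y\times\Gamma$. We apply Lemma~\ref{criterion} to it. Condition (b) follows from (S1) and (T1).

For (a), let $N$ be a neighborhood of $1_G$. Take $v$ as in (T2), and take $k$ with $(k,v)\in S$. Suppose that $(h,w)\in S$, $(w,g)\in T$ and $h\in kV_0k^{-1}$.
Then $(k^{-1}hk,v^{-1}wv)\in S$, so $|v^{-1}wv|\le1$ by (S2). Hence $g\in N$.

Thus a closed subgroup of $H_y$ has a continuous homomorphism onto $G$, and therefore onto every Polish group.
\hfill$\Box$

\begin{theorem}\label{char}
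For a Polish group $H$, the following are equivalent:
\begin{enumerate}
\item[(1)] $H$ induces a complete orbit equivalence relation;
\item[(2)] $H$ classifies every orbit equivalence relation which is Borel;
\item[(3)] $H$ has a surjectively universal closed subgroup;
\item[(4)] $H$ involves every Polish group.
\end{enumerate}
\end{theorem}

{\bf Proof.} (1)$\Rightarrow$(2) and (3)$\Rightarrow$(4) are trivial.

For (2)$\Rightarrow$(3), let $Y$ be as in Theorem~\ref{bk}(ii). Each $E_\alpha$ is a Borel orbit equivalence relation, so $E_\alpha\le_BE_H^Y$.
Now apply Theorem~\ref{stab}.

For (4)$\Rightarrow$(1), take the same $Y$. By (4) and Theorem~\ref{bk}(i), every orbit equivalence relation is induced by a continuous action of a closed
subgroup of $H$ on a Polish space. By Theorem~\ref{mh} it is classified by $H$, and so it is Borel reducible to $E_H^Y$.
\hfill$\Box$

\medskip
For example, the group of bi-absolutely continuous homeomorphisms of the Hilbert cube, which by \cite{HV} satisfies (1) without being universal,
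has a surjectively universal closed subgroup.

Combining Theorems~\ref{char} and~\ref{mh}, we see that a group which classifies all orbit equivalence relations can reproduce their orbit spaces exactly.

\begin{corollary}
Suppose that $H$ induces a complete orbit equivalence relation. Then for every Polish group $G$, every Polish $G$-space $X$ is a closed subset of a
Polish $H$-space in which each $H$-orbit meets $X$ in exactly one $G$-orbit.
\end{corollary}

Theorem~\ref{stab} also gives an obstruction to completeness which places no restriction on the acting group.

\begin{corollary}
Let $\cal K$ be a class of Polish groups which is closed under passing to involved groups and does not contain all Polish groups.
If all stabilizers of a Borel $H$-space $Y$ belong to $\cal K$, then some Borel orbit equivalence relation is not Borel reducible to $E_H^Y$.
\end{corollary}

This applies, for instance, when all stabilizers are non-Archimedean, or when they all admit complete left-invariant metrics.

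The conclusion of Theorem~\ref{stab} cannot be obtained from a single $E_\alpha$, because $E_\alpha$ is itself induced by a free action.
We do not know whether a single Borel equivalence relation suffices in Theorem~\ref{char}(2), as it does in Allison's theorem on $S_\infty$.

\end{document}
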